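\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\def\FF{{\mathbb F}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\XX{{\mathbb X}}
\def\Aff{{\mathbb A}}
\def\mk{\mathfrak}
\def\mc{\mathcal}
\def\J{{\mathcal J}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\Ver}{Ver}
\def\brk{\underline{\rk}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{rem}{Remark}[section]
\newtheorem{df}{Definition}[section]

\begin{document}

\begin{center}
{\large\bf A QUASI-POLYNOMIAL BOUND FOR WARING RANK\\
IN TERMS OF BORDER RANK}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
The Waring rank of a form of degree $d$ is the least number of $d$-th powers of linear forms
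which add up to it. We prove that a limit of forms of rank $r$ has rank at most
$d\cdot r^{O(\log r)}$, in any number of variables. This is the bound conjectured by Dutta and
Lysikov; it improves Shpilka's bound $d\cdot r^{O(\sqrt r)}$. We deduce it from a geometric
statement: every smoothable scheme of length $r$ in an affine space lies on a reduced union of
$r^{O(\log r)}$ lines. The same statement bounds rank in terms of smoothable rank on every
homogeneous projective variety. The proof uses multiplier ideals of colliding fat points. It also
shows that the Brian\c con--Skoda exponent of a smoothable ideal is at most logarithmic in its
colength.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

We work over an algebraically closed field $\FF$ of characteristic $0$. Consider a projective
variety $\XX$ spanning $\PP(V)$. The {\it rank} $\rk\psi$ of a vector $\psi\in V$ is the least
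number of vectors on the cone over $\XX$ with sum $\psi$. The closure in $\PP(V)$ of the set of
points of rank at most $r$ is the {\it secant variety} $\sigma_r(\XX)$. The {\it border rank}
$\brk\,\psi$ is the least $r$ for which $[\psi]\in\sigma_r(\XX)$.

For matrices the two numbers agree. Petukhov and Tsanov \cite{PT} determined all homogeneous
varieties with this property, and their list is short. On all other homogeneous varieties the rank
can jump up in a limit, and one would like to know by how much. The question matters because
equations and semi-continuous invariants measure border rank, whereas actual decompositions are
counted by rank.

The basic example is the Veronese variety $\Ver_d(\PP(U))\subset\PP(S^dU)$, whose rank function is
the {\it Waring rank} of forms of degree $d$. For $d\ge3$ the form $x^{d-1}y$ has border rank $2$
and rank $d$. So an upper bound for the rank on $\sigma_r$ must grow at least linearly in $d$, and
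the problem is to control the dependence on $r$. Our main result is the following.

\begin{theorem}\label{Tmain}
Let $F\in S^dU$ be a form of degree $d\ge1$ and border rank $r\ge1$. Then
$$
\rk F\;\le\; d\cdot(2r)^{256\ln(2r)}.
$$
\end{theorem}

We have not tried to optimize the constant. The theorem has the following immediate consequence.

\begin{coro}
A sequence of forms $F_n$ of degree $n^{O(1)}$ has rank $2^{(\log n)^{O(1)}}$ if and only if it
has border rank $2^{(\log n)^{O(1)}}$.
\end{coro}

Let us compare this with earlier results. A form of border rank $r$ involves at most $r$ essential
variables, so its rank is at most $\binom{r+d-1}{d}$. The first general bound linear in $d$ was
$4^rd$, due to Dutta, Gesmundo, Ikenmeyer, Jindal and Lysikov \cite{DGIJL}. Shpilka \cite{Sh}
lowered it to $d\cdot r^{10\sqrt r}$, which is the best bound we know of in the literature. Dutta
and Lysikov \cite[Open question 4]{DL} conjectured the bound $r^{O(\log r)}d^{O(1)}$.
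Theorem~\ref{Tmain} proves their conjecture, with the optimal dependence on $d$.

Theorem~\ref{Tmain} comes from a statement about finite schemes. Recall that such a scheme is
{\it smoothable} if it is a flat limit of reduced ones. We put
$$
N(r):=(2r)^{64\ln(2r)}.
$$

\begin{theorem}\label{Tlines}
Let $Z\subset\Aff^n$, $n\ge1$, be a smoothable scheme of length $r$ supported at one point. Then
$Z$ is a subscheme of a reduced union of at most $N(r)$ lines through this point.
\end{theorem}

This applies to an arbitrary homogeneous variety. Let $G$ be a semisimple group and let
$\XX(\lambda)=G[v^\lambda]\cong G/P$ be the closed orbit in the projectivization of an irreducible
module $V(\lambda)$, $\lambda\neq0$. Let $\mk n^-$ be the nilradical of a parabolic subalgebra
opposite to that of $P$, and let $D(\lambda)$ be the degree of the polynomial map
$$
\mk n^-\to V(\lambda),\qquad \xi\mapsto\exp(\xi)v^\lambda .
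$$
This degree is $d$ for $\Ver_d$, the number of factors for a Segre variety, and $\min\{k,n-k\}$ for
${\rm Gr}_k(\FF^n)$. The {\it smoothable rank} of $\psi$ is the least length of a smoothable
subscheme of $\XX(\lambda)$ whose linear span contains $[\psi]$.

\begin{theorem}\label{Tflag}
A vector $\psi\in V(\lambda)$ of smoothable rank at most $r$ satisfies
$$
\rk\psi\le (D(\lambda)+1)\,N(r).
$$
If $\lambda=d\mu$ with $\mu$ a dominant weight and $d\ge r-1$, then this inequality holds on the
whole of $\sigma_r(\XX(\lambda))$.
\end{theorem}

The proof has a by-product in commutative algebra. By the Brian\c con--Skoda theorem, the integral
closure $\overline{I^n}$ lies in $I$ for every ideal $I\subset\FF[x_1,\dots,x_n]$; see
\cite[\S9.6]{Laz}. For smoothable ideals the number of variables can be replaced by the logarithm
of the colength.

\begin{theorem}\label{TBS}
Let $I$ be the ideal of a smoothable subscheme of $\Aff^n$ of length $r$, supported at one point.
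Then $\overline{I^k}\subset I$ for every integer $k>\ln(2r)$.
\end{theorem}

This is sharp up to a constant factor. Indeed, $I=(x_1^2,\dots,x_n^2)$ is smoothable of colength
$2^n$, and $x_1\cdots x_n$ lies in $\overline{I^{\lfloor n/2\rfloor}}$ but not in $I$.

\begin{rem}
Forbes conjectured that Waring rank is bounded by a polynomial in $r$ and $d$; see \cite{DGIJL}.
We do not prove this. For $d\le\log r$ the trivial bound $r^d$ is already at most $r^{\log r}$, so
further progress requires a new estimate for forms of logarithmic degree. Note also that
smoothable rank can exceed border rank \cite{BB2}. Thus Theorem~\ref{Tflag} does not give the
analogue of Theorem~\ref{Tmain} for Segre varieties with many factors.
\end{rem}

The arguments of \cite{DGIJL,Sh} differentiate a border decomposition and remove summands from it.
We proceed differently and study the valuations attached to a collision of fat points. Several
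ingredients have known sources. Multiplier ideals of symbolic powers were used by Ein, Lazarsfeld
and Smith \cite{ELS}. Passing to a limit by means of the restriction theorem goes back to Angehrn
and Siu \cite{AS}. Lemma~\ref{Lcone} is a variant of inequalities of de Fernex, Ein and
Musta\c t\u a \cite{dFEM1,dFEM2} and de Fernex \cite{dF}, and we prove it by their method.
Monomials with few divisors were studied, in connection with sums of powers, by Forbes, Ghosh and
Saxena \cite{FGS}.

Section~\ref{Sprel} collects the results which we quote, and Section~\ref{Splan} outlines the
proof. In Section~\ref{Sfat} we construct the valuations and prove Theorem~\ref{TBS}. In
Section~\ref{Sapprox} we approximate each valuation by one in logarithmically many variables.
Theorem~\ref{Tlines} is proved in Section~\ref{Slines}, and Theorems~\ref{Tflag} and~\ref{Tmain}
in Section~\ref{Srank}.

\section{Preliminaries}\label{Sprel}

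We write $S=\FF[x_1,\dots,x_n]$ and $\mk m=(x_1,\dots,x_n)$. For $T\subset\{1,\dots,n\}$ we let
$S_T\subset S$ be the subalgebra generated by the $x_i$ with $i\in T$. Following \cite{FGS}, we
call
$$
\cs(x^u):=(u_1+1)\cdots(u_n+1)
$$
the {\it cone size} of the monomial $x^u$. It is larger than the degree of $x^u$. Given a monomial
order, the monomials outside the initial ideal $\ini J$ are called {\it standard} for the ideal
$J$. They form a basis of $S/J$.

By a {\it valuation} we mean a real valuation $\nu$ of $\FF(x_1,\dots,x_n)$, trivial on
$\FF^\times$ and non-negative on $S$, with $\nu(0)=\infty$. The ideal of all $f\in S$ with
$\nu(f)>b$ is denoted by $\{\nu>b\}$.

\subsection{Finite schemes and secant varieties}\label{SSfin}

Let $C$ be a smooth irreducible affine curve with a point $o$, and let $p_1,\dots,p_r:C\to\Aff^n$
be distinct morphisms. Let $\mc P_j\subset S\otimes\FF[C]$ be the ideal of the graph of $p_j$. For
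an ideal $\mc A\subset S\otimes\FF[C]$ we write $\mc A|_o\subset S$ for its image under evaluation
at $o$. The ideal
\begin{equation}\label{Elimit}
I=(\mc P_1\cap\dots\cap\mc P_r)|_o
\end{equation}
defines a smoothable scheme of length $r$, supported at the points $p_j(o)$. Every smoothable
subscheme of $\Aff^n$ arises in this way: take a curve through it in the Hilbert scheme whose
general point is a reduced scheme, and make a finite base change which splits the family into
sections.

We need two further facts.

(S1) Smoothability of a finite subscheme of a smooth variety does not depend on the ambient smooth
variety, and it holds if and only if every connected component is smoothable
\cite[Theorem 1.1]{BJ}.

(S2) Let $\XX\subset\PP(U)$ be a projective variety of positive dimension and let $d\ge r-1$. Then
every point of $\sigma_r(\Ver_d(\XX))$ lies in the span of $\Ver_d(Z)$ for some scheme
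$Z\subset\XX$ of length at most $r$ which is smoothable in $\XX$
\cite[Lemma 2.1.6]{BGL}; see also \cite{BB1}.

\subsection{Multiplier ideals}\label{SSmult}

Our reference is \cite[Chapter 9]{Laz}. Let $M$ be a smooth affine variety, $\mk a\subset\FF[M]$ a
non-zero ideal and $c>0$ a rational number. For a prime divisor $E$ on a smooth birational model
$M'\to M$, put $A_E=1+\ord_EK_{M'/M}$. The multiplier ideal $\J(\mk a^c)$ consists of all
$f\in\FF[M]$ such that
\begin{equation}\label{Emult}
\ord_Ef>c\cdot\ord_E\mk a-A_E\quad\text{for all }E.
\end{equation}
It suffices to test the finitely many $E$ with $\ord_E\mk a>0$ on one log resolution of $\mk a$.
We use the following properties.

(M1) If $\mk p$ is the ideal of a smooth irreducible subvariety of codimension $n$ and
$\mk a\subset\mk p^m$, then $\J(\mk a^{n/m})\subset\mk p$. This is (\ref{Emult}) for the divisor
obtained by blowing up $\mk p$, which has $A_E=n$.

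(M2) {\it Restriction theorem} \cite[\S9.5.A]{Laz}. If $H\subset M$ is a smooth irreducible
hypersurface with $\mk a|_H\ne0$, then $\J((\mk a|_H)^c)\subset\J(\mk a^c)|_H$.

(M3) {\it Howald's theorem} \cite{How}. Let $\mk b\subset S$ be a monomial ideal with Newton
polyhedron $Q$. Then $\J(\mk b^c)$ is spanned by the monomials $x^u$ for which $u+(1,\dots,1)$ is
an interior point of $cQ$.

\section{Plan of proof of Theorem~\ref{Tmain}}\label{Splan}

The proof is organized around the following notion.

\begin{df}\label{Dsmall}
A valuation $\nu$ is {\it $r$-small} if, for every $T\subset\{1,\dots,n\}$ and every rational
$b\ge0$, the image of $S_T$ in $S/\{\nu>b\}$ is spanned by the monomials of $S_T$ of cone size at
most $2re^b$.
\end{df}

Let $Z$ be a collision of $r$ points, with ideal $I$. We replace the points by fat points of large
multiplicity, let these collide, and take a multiplier ideal of the limit. This gives an ideal
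inside $I$ which is an intersection of ideals $\{\nu>\beta\}$, with $\nu$ $r$-small and
$\beta\le\ln(2r)$. This is Proposition~\ref{Pval}, and it is where smoothability is used.

Next, we fix an $r$-small valuation. In Proposition~\ref{Papprox} we find $O(\log r)$ coordinates
such that every other coordinate is a rational function of them, up to an error of value greater
than $1/12$. A product of $O(\log r)$ such errors has value greater than $\beta$. Hence, by Taylor's
formula, $Z$ lies in a neighbourhood of order $O(\log r)$ of a union of rational varieties of
dimension $O(\log r)$.

Interpolation replaces this neighbourhood by $r^{O(\log r)}$ reduced points, and
Theorem~\ref{Tlines} follows. Finally, we pass from a border decomposition of a form to a
smoothable scheme. For $d\ge r-1$ this is (S2), and for smaller $d$ it is Lemma~\ref{Llow}.

\section{Collisions of fat points}\label{Sfat}

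In this section we prove the following proposition and deduce Theorem~\ref{TBS} from it.

\begin{prop}\label{Pval}
Let $I\subset S$ be the ideal of a smoothable scheme of length $r$ supported at the origin. There
are a finite set $\mc V$ of $r$-small valuations and numbers $\beta_\nu$, $\nu\in\mc V$, such that

a) $0\le\beta_\nu\le\ln(2r)$, and $\nu(f)\ge1$ for all $f\in I$;

b) $\bigcap_{\nu\in\mc V}\{\nu>\beta_\nu\}\subset I$;

c) $|\mc V|\le(2rn)^{\log_2(2r)}$.
\end{prop}

The proposition rests on two lemmas.

\begin{lemma}\label{Lfat}
Let $I$ be as above. For every $m\ge1$ there is an ideal $\mk a\supset I^m$ of colength
$r\binom{m+n-1}{n}$ such that $\J(\mk a^{n/m})\subset I$.
\end{lemma}

\begin{lemma}\label{Lcone}
Let $\mk a\subset S$ be an $\mk m$-primary ideal of colength $\ell$ and let $c>0$ be rational. For
any monomial order, every standard monomial $x^u$ of $\J(\mk a^c)$ satisfies
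$$
\cs(x^u)\le n!\,\ell\,(c/n)^n .
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lfat}]
Write $I$ as in (\ref{Elimit}). Put $\mc A=\mc P_1^m\cap\dots\cap\mc P_r^m$ and $\mk a=\mc A|_o$.
Then $I^m\subset\mk a$. The $\FF[C]$-module $(S\otimes\FF[C])/\mc A$ embeds in
$\bigoplus_j(S\otimes\FF[C])/\mc P_j^m$, which is free of rank $r\binom{m+n-1}{n}$. The embedding
is an isomorphism at the generic point of $C$, because the $p_j$ are distinct. So the first module
is locally free of the same rank, and this rank is the colength of $\mk a$.

By (M1), $\J(\mc A^{n/m})\subset\mc P_j$ for every $j$. Now (M2), applied to
$\Aff^n\times\{o\}\subset\Aff^n\times C$, gives
$$
\J(\mk a^{n/m})\subset\J(\mc A^{n/m})|_o\subset(\mc P_1\cap\dots\cap\mc P_r)|_o=I. \qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lcone}]
Put $J=\J(\mk a^c)$ and $\mk b=\ini\mk a$. We first check that
\begin{equation}\label{Ein}
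\J(\mk b^c)\subset\ini J .
\end{equation}
Choose an integral weight vector which induces the given initial ideals of both $\mk a$ and $J$.
Let $\tilde{\mk a},\tilde J\subset S[t]$ be the corresponding flat degenerations
\cite[\S15.8]{Eis}. Their fibres at $t=0$ are $\mk b$ and $\ini J$. Over $t\neq0$ one and the same
rescaling of the variables makes both families constant. Hence $\J(\tilde{\mk a}^c)$ and
$\tilde J$ agree after inverting $t$. Since $t$ is not a zero divisor modulo $\tilde J$, we get
$\J(\tilde{\mk a}^c)\subset\tilde J$. Restricting to $t=0$ and using (M2) we obtain (\ref{Ein}).

Let $x^u$ be standard for $J$, let $Q$ be the Newton polyhedron of $\mk b$, and put
$u'=u+(1,\dots,1)$. By (\ref{Ein}) and (M3), $u'$ is not an interior point of $cQ$. So there is a
non-zero $w\in\mathbb R^n$ with $\langle w,z\rangle\ge\langle w,u'\rangle$ for all $z\in cQ$. As
$Q$ is stable under adding non-negative vectors, all $w_i\ge0$. We rescale $w$ so that
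$\langle w,u'\rangle=c$. Then $\langle w,z\rangle\ge1$ on $Q$. Since $Q$ meets every coordinate
axis, all $w_i>0$.

Consider the simplex $\Sigma=\{z\in\mathbb R_{\ge0}^n:\langle w,z\rangle<1\}$. Its lattice points
$a$ are exponents of monomials outside $\mk b$, so there are at most $\ell$ of them. The cubes
$a+[0,1)^n$ cover $\Sigma$, and therefore
$$
\ell\ge{\rm vol}\,\Sigma=\frac1{n!\,w_1\cdots w_n}.
$$
On the other hand, the inequality between arithmetic and geometric means gives
$\prod_iw_i(u_i+1)\le(c/n)^n$. The two inequalities imply the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Pval}]
Choose $m$ so large that $m(m+1)\cdots(m+n-1)\le2m^n$, and take $\mk a$ from Lemma~\ref{Lfat}. It
is $\mk m$-primary. For rational $b>-n$ put
$$
J_b:=\J(\mk a^{(n+b)/m}).
$$
Then $J_0\subset I$. By Lemma~\ref{Lcone}, for any monomial order, each standard monomial of $J_b$
satisfies
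\begin{equation}\label{Ecs}
\cs(x^u)\le r\,\frac{m(m+1)\cdots(m+n-1)}{m^n}\Bigl(1+\frac bn\Bigr)^n\le2re^b .
\end{equation}

Fix a log resolution of $\mk a$. To each divisor $E$ on it with $\ord_E\mk a>0$ we attach
$$
\nu=\frac{m}{\ord_E\mk a}\ord_E,\qquad \beta_\nu=n-\frac{mA_E}{\ord_E\mk a}<n .
$$
With this notation (\ref{Emult}) reads
\begin{equation}\label{EJb}
J_b=\bigcap_\nu\{\nu>\beta_\nu+b\}.
\end{equation}
Let $\mc V$ be a minimal set of these valuations with $J_0=\bigcap_{\nu\in\mc V}\{\nu>\beta_\nu\}$.
Part b) is then clear.

Let $\nu\in\mc V$. Minimality gives $\beta_\nu\ge0$, since otherwise $\{\nu>\beta_\nu\}=S$. Take
$b=-\beta_\nu>-n$. By (\ref{EJb}) we have $1\notin J_b$, so the monomial $1$ is standard for
$J_b$. Then (\ref{Ecs}) gives $1\le2re^{-\beta_\nu}$, that is, $\beta_\nu\le\ln(2r)$. If $f\in I$,
then $f^m\in\mk a$, and so $\nu(f)\ge1$. This proves a).

Next we show that $\nu$ is $r$-small. Fix $T$ and a rational $b\ge0$. Use a lexicographic order in
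which the variables outside $T$ are larger than those in $T$. A polynomial whose leading monomial
lies in $S_T$ then lies in $S_T$. Hence division with remainder shows that every element of $S_T$
is congruent modulo $J_b$ to a combination of standard monomials belonging to $S_T$. These have
cone size at most $2re^b$ by (\ref{Ecs}). It remains to note that $J_b\subset\{\nu>b\}$, by
(\ref{EJb}) and $\beta_\nu\ge0$.

Finally, intersect the ideals $\{\nu>\beta_\nu\}$, $\nu\in\mc V$, one at a time. By minimality the
colength grows at each step, so $|\mc V|\le\dim S/J_0$. A monomial of cone size at most $2r$ is a
product of $\lfloor\log_2(2r)\rfloor$ factors of the form $x_i^a$ with $0\le a<2r$. Together with
(\ref{Ecs}) for $b=0$, this gives c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TBS}]
We may assume that the support is the origin. Let $f\in\overline{I^k}$. Applying $\nu\in\mc V$ to
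an equation of integral dependence and using part a), we get
$\nu(f)\ge k>\ln(2r)\ge\beta_\nu$. By part b), $f\in I$.
\end{proof}

\section{Reduction to logarithmically many variables}\label{Sapprox}

Here we show that, up to a fixed precision, an $r$-small valuation sees only $O(\log r)$
independent coordinates.

\begin{prop}\label{Papprox}
Let $\nu$ be an $r$-small valuation. There is a set $T\subset\{1,\dots,n\}$ with
$|T|\le12\ln(2r)$ and, for each $i\notin T$, there are polynomials $g_i,h_i\in S_T$ of degree at
most $5r^2$, with $g_i\ne0$, such that
$$
\nu\Bigl(x_i-\frac{h_i}{g_i}\Bigr)>\frac1{12}.
$$
\end{prop}

Let $H_T(b)$ be the dimension of the image of $S_T$ in $S/\{\nu>b\}$. It is finite and
non-decreasing in $b$. We call $T$ {\it free} if
$$
H_T(|T|/12)\ge2^{|T|}.
$$
The empty set is free. The first lemma below bounds the size of a free set, and the second one
describes what prevents it from being enlarged.

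\begin{lemma}\label{Lfree}
A free set has at most $12\ln(2r)$ elements.
\end{lemma}

\begin{lemma}\label{Ldouble}
Suppose that $T$ is free, $i\notin T$, and $T\cup\{i\}$ is not free. Put $s=|T|$. Then there are
$g,h\in S_T$ with
$$
\nu(g)\le\frac s{12},\qquad \nu(gx_i-h)>\frac{s+1}{12}.
$$
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{Lfree}]
Put $s=|T|$. The number of monomials in $s$ variables with cone size at most $K$ is bounded by
$$
\sum_{u\in\mathbb Z_{\ge0}^s}\Bigl(\frac K{\cs(x^u)}\Bigr)^3=K^3\zeta(3)^s .
$$
We take $K=2re^{s/12}$. Since $\zeta(3)<1.21$ and $e^{1/2}<1.65$, we have $\zeta(3)<2e^{-1/2}$.
As $\nu$ is $r$-small,
$$
2^s\le H_T(s/12)\le(2r)^3e^{s/4}\zeta(3)^s\le(2r)^3\,2^se^{-s/4}.
$$
Thus $s/4\le3\ln(2r)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Ldouble}]
Put $b=(s+1)/12$. Let $B\subset B'$ be the images of $S_T$ and $S_{T\cup\{i\}}$ in $S/\{\nu>b\}$.
Consider the linear map
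$$
S_T\to B'/B,\qquad g\mapsto gx_i .
$$
If the conclusion fails, its kernel is contained in $\{\nu>s/12\}$. Then its rank is at least
$H_T(s/12)$, and
$$
H_{T\cup\{i\}}(b)=\dim B+\dim B'/B\ge H_T(b)+H_T(s/12)\ge2^{s+1}.
$$
So $T\cup\{i\}$ is free, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Papprox}]
Let $T$ be a free set of the largest possible size $s$. By Lemma~\ref{Lfree}, $s\le12\ln(2r)$. Put
$b=(s+1)/12$. For $i\notin T$ take $g_i,h_i$ from Lemma~\ref{Ldouble}. Both inequalities of that
lemma persist if we change $g_i$ and $h_i$ by elements of $\{\nu>b\}$. As $\nu$ is $r$-small, we
may therefore assume that all monomials of $g_i$ and $h_i$ have cone size at most
$$
2re^b\le(2r)^2e^{1/12}<5r^2 .
$$
This bounds the degrees. We have $g_i\ne0$ because $\nu(g_i)$ is finite, and
$$
\nu(x_i-h_i/g_i)=\nu(g_ix_i-h_i)-\nu(g_i)>1/12. \qedhere
$$
\end{proof}

\section{Smoothable schemes and unions of lines}\label{Slines}

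This section contains the proof of Theorem~\ref{Tlines}. The case $r=1$ is trivial, so let
$r\ge2$. We move the support of $Z$ to the origin and replace $\Aff^n$ by the linear span of $Z$.
By (S1), $Z$ is still smoothable, and now $1\le n\le r-1$. Let $I$ be the ideal of $Z$. Put
$$
L=\ln(2r)>1,\qquad k=\lfloor12L\rfloor .
$$
Let $\mc V$ and $\beta_\nu$ be given by Proposition~\ref{Pval}. We use two lemmas.

\begin{lemma}\label{LY}
For every $\nu\in\mc V$ there is a subvariety $Y\subset\Aff^n$ of dimension at most $12L$ with the
following properties.

a) If all partial derivatives of $f\in S$ of orders $0,\dots,k$ vanish on $Y$, then
$\nu(f)>\beta_\nu$.

b) The restrictions to $Y$ of the polynomials of degree less than $r$ form a space of dimension at
most $(2r)^{48L}$.
\end{lemma}

\begin{lemma}\label{Lpoints}
For every $\nu\in\mc V$ there is a set $\Gamma_\nu\subset\Aff^n$ of at most $(2r)^{61L}$ points
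such that every $f\in S$ of degree less than $r$ vanishing on $\Gamma_\nu$ satisfies
$\nu(f)>\beta_\nu$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{LY}]
Take $T,g_i,h_i$ from Proposition~\ref{Papprox} and put $s=|T|\le12L$. Define $\rho_i=x_i$ for
$i\in T$ and $\rho_i=h_i/g_i$ for $i\notin T$. Let $Y$ be the closure of the image of the rational
map $\rho=(\rho_1,\dots,\rho_n)$ from $\Aff^s$ to $\Aff^n$. A polynomial $f$ vanishes on $Y$ exactly
when the rational function $f(\rho)$ is zero.

For all $i$ we have $\nu(x_i-\rho_i)>1/12$, and hence $\nu(\rho_i)\ge0$. Let $f$ be as in a). In
the field $\FF(x_1,\dots,x_n)$, Taylor's formula gives the finite sum
$$
f=\sum_{|u|\ge k+1}\frac{(\partial^uf)(\rho)}{u!}\,(x-\rho)^u .
$$
Each coefficient is a polynomial in the $\rho_i$, so its value is non-negative. Therefore
$\nu(f)>(k+1)/12>L\ge\beta_\nu$.

For b), put $g=\prod_{i\notin T}g_i$. Then $g$ and all $g\rho_i$ are elements of $S_T$ of degree at
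most $5r^2n$. If $\deg f<r$, then $g^{r-1}f(\rho)$ is an element of $S_T$ of degree less than
$5r^4$. So the space in question has dimension at most $(5r^4)^s\le(2r)^{4s}\le(2r)^{48L}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lpoints}]
By Lemma~\ref{LY}\,b), there is a set $P\subset Y$ of at most $(2r)^{48L}$ points such that a
polynomial of degree less than $r$ vanishing on $P$ vanishes on $Y$. Choose also a set
$W\subset\Aff^n$ on which no non-zero polynomial of degree at most $k$ vanishes identically, with
$$
|W|=\binom{n+k}{k}\le(n+1)^k\le(2r)^{12L}.
$$
Put
$$
\Gamma_\nu=\{p+\tau w:\ p\in P,\ w\in W,\ \tau=0,1,\dots,r-1\}.
$$
Since $r\le(2r)^L$, this set has at most $(2r)^{61L}$ points.

Suppose that $\deg f<r$ and that $f$ vanishes on $\Gamma_\nu$. For $p\in P$ write
$f(p+z)=\sum_jf_{p,j}(z)$, with $f_{p,j}$ homogeneous of degree $j$. For $w\in W$ the polynomial
$\tau\mapsto f(p+\tau w)$ has $r$ roots, so $f_{p,j}(w)=0$ for all $j$. By the choice of $W$, we
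get $f_{p,j}=0$ for $j\le k$. Thus the derivatives of $f$ of order at most $k$ vanish on $P$. They
have degree less than $r$, so they vanish on $Y$. Now apply Lemma~\ref{LY}\,a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tlines}]
Put $\Gamma=\bigcup_{\nu\in\mc V}\Gamma_\nu$. Since $n<r$, Proposition~\ref{Pval}\,c) gives
$|\mc V|\le(2r)^{2L/\ln2}\le(2r)^{3L}$. Hence $|\Gamma|\le(2r)^{64L}=N(r)$. By
Lemma~\ref{Lpoints} and Proposition~\ref{Pval}\,b), every polynomial of degree less than $r$
vanishing on $\Gamma$ belongs to $I$.

Choose at most $N(r)$ lines through the origin whose union contains $\Gamma$. The ideal of this
reduced union is homogeneous. Its homogeneous elements of degree less than $r$ lie in $I$, as we
have just seen. Those of higher degree lie in $\mk m^r$, which is contained in $I$ because $S/I$ is
local of length $r$. So $Z$ is a subscheme of the union.
\end{proof}

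\section{Bounds for the rank}\label{Srank}

We now derive the two remaining theorems from Theorem~\ref{Tlines}.

\subsection{Homogeneous varieties}

\begin{proof}[Proof of Theorem~\ref{Tflag}]
Let $[\psi]$ lie in the span of a smoothable scheme $Z\subset\XX(\lambda)$ of length at most $r$.
The map $\xi\mapsto[\exp(\xi)v^\lambda]$ identifies $\mk n^-$ with a dense open subset of
$\XX(\lambda)$. After acting by a general element of $G$, we may assume that this subset contains
$Z$.

By (S1), the connected components $Z_1,\dots,Z_q$ of $Z$ are smoothable in $\mk n^-$. Let
$r_1,\dots,r_q$ be their lengths. The function $N(r)/r$ is increasing, so $\sum_jN(r_j)\le N(r)$.
By Theorem~\ref{Tlines}, $Z$ lies on a reduced union of at most $N(r)$ affine lines in $\mk n^-$.

A linear form on $V(\lambda)$ which vanishes on the images of these lines vanishes on $Z$, and
hence on $\psi$. So $\psi$ lies in the span of these images. On each line, $\exp(\xi)v^\lambda$ is a
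vector-valued polynomial of degree at most $D(\lambda)$ in one variable. Its values therefore lie
in the span of $D(\lambda)+1$ of them. This gives $\rk\psi\le(D(\lambda)+1)N(r)$.

The last assertion follows from (S2), since $\XX(d\mu)=\Ver_d(\XX(\mu))$.
\end{proof}

\subsection{Veronese varieties}

In small degree a form of border rank $r$ need not lie in the span of a subscheme of length $r$ of
the Veronese variety. We use instead a scheme at the origin of the vector space $U$. Let
$S=\FF[U]$, and denote by $f_j$ the homogeneous component of degree $j$ of $f\in S$. We pair forms
of degree $d$ in $S$ with $S^dU$ by the rule $\langle f,l^d\rangle=f(l)$, $l\in U$.

\begin{lemma}\label{Llow}
Let $F\in S^dU$ have border rank $r$. There is a smoothable scheme $Z\subset U$ of length at most
$rd+1$, supported at the origin, such that $\langle f_d,F\rangle=0$ for every $f$ in the ideal
of $Z$.
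\end{lemma}

\begin{proof}
The form $F$ lies in the closure of the image of the map $(l_1,\dots,l_r)\mapsto\sum_jl_j^d$.
Hence there are a smooth irreducible affine curve $C$, a point $o\in C$ and rational maps
$l_1,\dots,l_r$ from $C$ to $U$ such that $\sum_jl_j^d$ is regular at $o$, with value $F$. After
shrinking $C$, we may assume that the $l_j$ are regular outside $o$ and that the ideal of $o$ is
generated by one function $t$. Let $q\ge0$ bound the orders of the poles of the $l_j$, and put
$M=2q+1$.

Consider the morphisms $C\to U$ given by $0$ and by $\eta t^Ml_j$, where $1\le j\le r$ and
$\eta^d=1$. All of them vanish at $o$. Let $\mc I\subset S\otimes\FF[C]$ be the ideal of the union
of their graphs. By Subsection~\ref{SSfin}, $\mc I|_o$ defines a smoothable scheme $Z$ of length at
most $rd+1$, supported at the origin.

For $\tilde f\in S\otimes\FF[C]$ define a rational function on $C$ by
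$$
\Phi(\tilde f)=\frac1{d\,t^{Md}}\sum_{j,\eta}\bigl(\tilde f(\eta t^Ml_j)-\tilde f(0)\bigr)
=\sum_{a\ge1}t^{Md(a-1)}\sum_j\tilde f_{ad}(l_j).
$$
For $a\ge2$ the corresponding term vanishes at $o$, since $M(a-1)>qa$. The term with $a=1$ equals
$\langle\tilde f_d,\sum_jl_j^d\rangle$. So $\Phi(\tilde f)$ is regular at $o$, and its value there is
$\langle f_d,F\rangle$, where $f=\tilde f|_o$. If $\tilde f\in\mc I$, then $\Phi(\tilde f)=0$ by the
first formula. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
We may assume that $r\ge2$. We must show that $\rk F\le d\,N(r)^4$.

If $d\ge r-1$, then Theorem~\ref{Tflag} for $G=SL(U)$ gives
$\rk F\le(d+1)N(r)\le d\,N(r)^4$.

Let $d<r-1$ and take $Z$ from Lemma~\ref{Llow}. Its length is at most $r^2$. By
Theorem~\ref{Tlines}, it lies on a reduced union of lines $\FF l_1,\dots,\FF l_R$ with
$R\le N(r^2)$. A form $f\in S$ of degree $d$ with $f(l_1)=\dots=f(l_R)=0$ belongs to the ideal of
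$Z$, so $\langle f,F\rangle=0$. By duality, $F$ is a linear combination of $l_1^d,\dots,l_R^d$.
Finally,
$$
R\le\exp\bigl(64\ln^2(2r^2)\bigr)\le\exp\bigl(256\ln^2(2r)\bigr)=N(r)^4. \qedhere
$$
\end{proof}

\end{document}
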